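\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\Normal}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\nh}{\widehat{n}}
\newcommand{\Nh}{\widehat{N}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spec}{spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{One-parameter scaling and universal conductance fluctuations\\ in thick disordered wires}
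\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a wire with $N$ channels made of independent isotropic scatterers in series, with ($\beta=1$) or without ($\beta=2$) time reversal symmetry. This is the model of quantum transport behind the DMPK equation and the Muttalib-Borodin ensemble. The transmission eigenvalues of the scatterers are arbitrary, and we only ask that each scatterer conducts much better than the whole wire. We prove that, as $N\to\infty$, the conductance remembers the scatterers only through the Ohmic resistance $R$ of the wire. If $R\to0$, the conductance minus its Ohmic value converges to a Gaussian variable with mean $(1-2/\beta)/3$ and variance $2/(15\beta)$. If $R\to s\in(0,\infty)$, the whole sequence of transmission eigenvalues converges to a law that depends only on $\beta$ and $s$. These laws interpolate between Gaussian and log-normal conductance. The proof uses no exact solution. It closes the channels of the wire one at a time, an operation that nearly conserves resistance and makes every scatterer weak.
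\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and statement of main results}

\subsection{The model}

A \emph{scatterer} with $N$ channels is a unitary matrix $S$ of size $2N$. It is symmetric if time reversal is a symmetry ($\beta=1$), and unrestricted otherwise ($\beta=2$). Its reflection and transmission blocks have the polar form
\begin{equation}\label{eq:polar}
S=\begin{pmatrix}\sr&\st'\\ \st&\sr'\end{pmatrix}
=\begin{pmatrix}u&0\\0&v\end{pmatrix}
\begin{pmatrix}-\sqrt{1-T}&\sqrt T\\ \sqrt T&\sqrt{1-T}\end{pmatrix}
\begin{pmatrix}u'&0\\0&v'\end{pmatrix},
\end{equation}
where $u,v,u',v'\in U(N)$, with $u'=u^\tp$ and $v'=v^\tp$ if $\beta=1$. The entries $1\ge T_1\ge\dots\ge T_N\ge0$ of the diagonal matrix $T$ are the \emph{transmission eigenvalues}, and $\sum_iT_i$ is the \emph{conductance}. The scatterer is \emph{isotropic} if the unconstrained unitary matrices in \eqref{eq:polar} are Haar distributed and independent of each other and of $T$. A \emph{wire} is a series composition
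\begin{equation}\label{eq:wire}
W=S_1\star S_2\star\dots\star S_M
\end{equation}
of independent isotropic scatterers; the product $\star$ is recalled in Section \ref{sec:series}. We refer to \cite{Bee} for the physical background. In spectral theory such chains are called random scattering zippers \cite{MaSB}.

Two predictions have shaped the study of the conductance $g$ of a disordered wire. The first is \emph{one-parameter scaling} \cite{AALR,ATAF}: the law of $g$ should depend on the disorder only through the classical resistance. The second is \emph{universal conductance fluctuations} \cite{Alt,LS}: while the wire is a good conductor, $g$ should fluctuate by an amount of order one that depends on nothing but $\beta$.

The usual starting point is to make the scatterers infinitely weak at fixed $N$. One then arrives at the equation of Dorokhov \cite{Dor} and Mello, Pereyra and Kumar \cite{MPK}, known as the DMPK equation. It states that $T_i=\cosh^{-2}x_i$, where $x(0)=0$ and
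\begin{equation}\label{eq:DMPK}
dx_i=\frac{dB_i}{\sqrt\beta}+\bigg(\frac{\coth 2x_i}{\beta}+\frac12\sum_{l\ne i}\big(\coth(x_i-x_l)+\coth(x_i+x_l)\big)\bigg)ds,\qquad 1\le i\le N.
\end{equation}
Here the $B_i$ are independent Brownian motions, and $s$ is the length of the wire in units of $N-1+2/\beta$ mean free paths. From a formal expansion of the moments of \eqref{eq:DMPK}, Mello and Stone \cite{MSt} found the variance $2/(15\beta)$ and the weak localization correction $(1-2/\beta)/3$ to Ohm's law. The supersymmetric sigma model gives the same values and also describes the crossover to localization \cite{IWZ,MMZ,BF}, again without proof.

For $\beta=2$, Beenakker and Rejaei \cite{BR} solved \eqref{eq:DMPK}. In the metallic regime their solution is close to a biorthogonal ensemble with interaction $\Delta(x^2)\Delta(\sinh^2x)$, where $\Delta$ is the Vandermonde determinant. Muttalib \cite{Mut} proposed $\Delta(x)\Delta(x^\theta)$ as a tractable substitute, and Borodin \cite{Bor} computed its hard edge limit for classical weights. This limit was shown to be independent of the potential for $1/\theta\in\mathbb N$ by Kuijlaars and Molag \cite{KM,Mol}, for $\theta\in\mathbb N$ by Wang and Zhang \cite{WZ}, and for all $\theta>0$ by Wang \cite{W}. These theorems vary the potential inside a determinantal family. The universality that motivated the ensemble is of another kind. It concerns a change of the scatterers, and it is also expected for $\beta=1$, where the model is not determinantal.

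The rigorous results in that direction concern the DMPK equation or its approximations. The equation and some of its relatives have been derived from the Anderson model on a strip in a weak coupling limit \cite{BD,BBD,VV}, and Bachmann, Butz and De Roeck \cite{BBD} proved Ohm's law for it in all three symmetry classes. For $\beta=2$, Wang and Yao \cite{WY} proved Ohm's law and universal conductance fluctuations for the biorthogonal approximation. Recently Wang and Wolfs \cite{WW} treated the pseudo-unitary ($\beta=2$) DMPK ensemble itself, and obtained its conductance fluctuations and its local statistics in the metallic and crossover regimes.

In this paper we prove both predictions for the wire \eqref{eq:wire}, for $\beta=1$ and $\beta=2$, with scatterers that need be neither weak nor identical.

\subsection{Statement of main results}

We consider a sequence of wires indexed by $N$. The number $M$ of scatterers and their transmission eigenvalues are deterministic and may depend on $N$ in any way. Let $G_j>0$ be the conductance of $S_j$, and put
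\begin{equation}\label{eq:R}
R=\sum_{j=1}^M\Big(\frac1{G_j}-\frac1N\Big),\qquad G_*=\min_{1\le j\le M}G_j .
\end{equation}
The term $1/N$ is the resistance of the ideal leads, which has to be counted only once. Thus Ohm's law predicts $g\approx(R+1/N)^{-1}$. Our only structural assumption is
\begin{equation}\label{eq:H}
RG_*\to\infty\qquad\text{as }N\to\infty .
\end{equation}
Equivalently, the leads and each single term of \eqref{eq:R} contribute a negligible fraction of the total resistance. This is the analogue of Feller's condition in the central limit theorem. We write $\Rightarrow$ for convergence in distribution.

The first result covers the whole metallic regime.

\begin{theorem}\label{thm:UCF}
Let $\beta\in\{1,2\}$. If \eqref{eq:H} holds and $R\to0$, then the conductance $g$ of the wire satisfies
\begin{equation}\label{eq:UCF}
g-\frac1{R+1/N}\ \Rightarrow\ \Normal\Big(\frac13\Big(1-\frac2\beta\Big),\ \frac{2}{15\beta}\Big).
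\end{equation}
The same holds for the conductance of the DMPK process \eqref{eq:DMPK} at time $R$, whenever $R\to0$ and $NR\to\infty$.
\end{theorem}

When $R$ is of order one, the length of the wire is comparable to the localization length, and the conductance is carried by a few channels. Let $\X$ be the set of nonincreasing summable sequences in $[0,1]$, with the $\ell^1$ metric. Finite sequences are padded with zeros. Denote by $\bT^{(n)}(s)\in\X$ the transmission eigenvalues of the DMPK process with $n$ channels at time $s$.

\begin{theorem}\label{thm:scaling}
Let $\beta\in\{1,2\}$ and $s>0$. As $n\to\infty$, $\bT^{(n)}(s)$ converges in distribution in $\X$ to a limit $\bT(s)$. For every sequence of wires that satisfies \eqref{eq:H} and $R\to s$, the transmission eigenvalues of $W$ satisfy
\begin{equation}
(T_1,T_2,\dots)\ \Rightarrow\ \bT(s)\qquad\text{in }\X .
\end{equation}
In particular, $g\Rightarrow\bg(s):=\sum_i\bT_i(s)$.
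\end{theorem}

So the limit laws of the conductance, and of all other transport coefficients that are continuous on $\X$, form one family indexed by $s$ for each $\beta$. The two ends of this family are a metal and an insulator.

\begin{theorem}\label{thm:ends}
We have
\begin{align}
\bg(s)-\frac1s\ &\Rightarrow\ \Normal\Big(\frac13\Big(1-\frac2\beta\Big),\ \frac{2}{15\beta}\Big), && s\to0,\label{eq:metal}\\
\frac{\log\bg(s)+2s/\beta}{2\sqrt{s/\beta}}\ &\Rightarrow\ \Normal(0,1), && s\to\infty.\label{eq:insulator}
\end{align}
\end{theorem}

\begin{rmk}
For $M$ identical barriers whose transmission eigenvalues all equal $\tau$, condition \eqref{eq:H} reads $M(1-\tau)\to\infty$, and $\tau$ may tend to $0$ or to $1$. Scatterers with closed channels ($T_i=0$) are allowed. Scatterers with random transmission eigenvalues, such as chaotic cavities described by Dyson's circular ensembles, are covered by conditioning on these eigenvalues, provided the hypotheses hold in probability. Condition \eqref{eq:H} cannot be dropped: $g$ is deterministic if $M=1$, and Proposition \ref{prop:weakCLT} gives a different variance when $NR$ has a finite limit.
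\end{rmk}

\begin{rmk}
For $\beta=2$, the special case of the DMPK process overlaps with \cite{WW}, where the limits are given by explicit kernels. To our knowledge, the statements for general scatterers are new for both values of $\beta$, and for $\beta=1$ the fluctuation theorem and the existence of $\bT(s)$ are new even for the DMPK process. Isotropy is essential in our proofs, so we make no claim about Anderson Hamiltonians at fixed disorder. We do not treat $\beta=4$, and all limits are in distribution.
\end{rmk}

\subsection{Proof strategy and methodological novelty}

The classical central limit theorem on a Lie group needs a fixed group and increments close to the identity. Here the dimension grows and the increments are not small. We remove both difficulties by one operation: we put perfect mirrors in all but $n$ of the channels at one end of the wire. This \emph{closing} has three properties.
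\begin{enumerate}[label=(\roman*)]
\item It commutes with series composition. The closed wire has the same law as an $n$-channel wire made of the closed scatterers (Proposition \ref{prop:commute}).
\item If $n\ll G_*$, it makes every scatterer weak while preserving the total resistance up to $o(R^2)$, which is the precision needed to see fluctuations of $g$ of order one (Proposition \ref{prop:slices}).
\item If $n\gg1/R$, it adds the known contact resistance $1/n-1/N$ and otherwise hardly changes the wire (Lemmas \ref{lem:one} and \ref{lem:many}).
\end{enumerate}
Condition \eqref{eq:H} says exactly that there is room for $1/R\ll n\ll G_*$. To prove (ii) and (iii), we close one channel at a time. An exact formula for a single step shows that the resistance is almost a martingale, with errors that are summable uniformly in $N$.

In the crossover regime $n$ can be kept fixed, and the classical theorem applies to the closed wire. In the metallic regime $n\asymp1/R$ diverges, and the scatterers may become weak arbitrarily slowly. Second order perturbation theory is then not accurate enough. We sum the leading terms of all orders with two loop equations, and conclude by the martingale central limit theorem.

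Several ingredients have earlier sources. Closing channels is the stub construction of mesoscopic physics \cite{BB}, and on unitary matrices it is Neretin's projection \cite{Ner}. Recovering a spectrum from a random reduction of bounded size follows Olshanski and Vershik \cite{OV} and Tao and Vu \cite{TV}. The equations for the moments in Section \ref{sec:weak} are discrete versions of those in \cite{MSt}, the additivity of resistance at leading order is part of Nazarov's circuit theory \cite{Naz}, and loop equations for Haar matrices are developed in \cite{CGM}.

\paragraph{Outline}
Section \ref{sec:prelim} contains the algebra of composition and closing, and the facts we need about the DMPK process. Section \ref{sec:closing} estimates the effect of closing, and Section \ref{sec:weak} treats wires of weak scatterers with many channels. The main theorems are proved in Section \ref{sec:proofs}. Standard estimates for Haar matrices are collected in Appendix \ref{app}.

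\paragraph{Notations}
We set
\[
\kappa=\frac2\beta-1\in\{0,1\},\qquad \nh=n+\kappa,\qquad \Nh=N+\kappa .
\]
The operator, Hilbert-Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_1$. A finite sequence $T$ is identified with a diagonal matrix, and $p_k=p_k(T)=\sum_iT_i^k$. Positive constants $c,C$ may change from line to line. They are absolute unless a dependence is indicated, and $a\lesssim b$ means $a\le Cb$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Series composition}\label{sec:series}

The product $S_1\star S_2$ is obtained by identifying the waves on the right of $S_1$ with those on the left of $S_2$ and eliminating them. This gives
\begin{equation}\label{eq:star}
\st=\st_2(1-\sr_1'\sr_2)^{-1}\st_1,\qquad \sr=\sr_1+\st_1'\sr_2(1-\sr_1'\sr_2)^{-1}\st_1,
\end{equation}
and similar formulas for $\st'$ and $\sr'$. The product is associative, and a product of independent isotropic scatterers is isotropic.

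We call a random $n\times n$ contraction $Y$ \emph{isotropic} if it has the law of $U\Sigma V$, where $\Sigma\ge0$ is diagonal, $U$ is an independent Haar unitary matrix, and $V$ is a further independent Haar matrix if $\beta=2$ and $V=U^\tp$ if $\beta=1$. Equivalently, the law of $Y$ is invariant under $Y\mapsto uYv$ for all unitary $u,v$ ($\beta=2$), or $Y$ is symmetric and its law is invariant under $Y\mapsto uYu^\tp$ ($\beta=1$). The block $\sr$ of an isotropic scatterer, which we call its \emph{reflection matrix}, is isotropic. In both cases $e^{i\vartheta}Y$ has the same law as $Y$. We refer to this as \emph{phase invariance}. It implies that all the inverses that we use exist almost surely.

To an $n\times n$ contraction $Y$ we attach
\begin{equation}\label{eq:rho}
D=1-Y^*Y,\qquad g=\tr D,\qquad h=\tr Y^*Y=n-g,\qquad \rho=\frac{h}{g\,\nh}.
\end{equation}
The eigenvalues of $D$ are the transmission eigenvalues, so $p_k=\tr D^k$. We call $\rho$ the resistance of $Y$. It satisfies
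\begin{equation}\label{eq:ohm}
\frac1g=\frac1n+\frac{\nh}{n}\rho,\qquad \rho\le\frac1g .
\end{equation}
In particular, the reflection matrices $Y_j$ of the scatterers in \eqref{eq:wire} satisfy $\sum_j\rho(Y_j)=RN/\Nh$.

For a diagonal matrix $0\le T\le1$, define
\begin{equation}\label{eq:circ}
T\circ Y=\spec\big(T^{1/2}Q^*(1-Y^*Y)QT^{1/2}\big),\qquad Q=(1-\Gamma Y)^{-1},\qquad \Gamma=(1-T)^{1/2}.
\end{equation}
Suppose that $S_1$ has the form \eqref{eq:polar}. By \eqref{eq:star}, the transmission eigenvalues of $S_1\star S_2$ are $T\circ(v'\sr_2v)$. If $S_2$ is isotropic and independent of $S_1$, then $v'\sr_2v$ is a copy of $\sr_2$ independent of $S_1$. Hence the transmission eigenvalues of $W$ have the law of the final state of the Markov chain
\begin{equation}\label{eq:chain}
T(j)=T(j-1)\circ Y_j,\qquad T(0)=(1,\dots,1).
\end{equation}

\subsection{Closing channels}

Let $Y$ be an $N\times N$ contraction, split into blocks so that $Y_{11}$ has size $n\le N$. Its \emph{closing} to $n$ channels is
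\begin{equation}\label{eq:closing}
Y^{[n]}=Y_{11}+Y_{12}(1-Y_{22})^{-1}Y_{21}.
\end{equation}
For $a\in\mathbb C^n$, let $Ea=(a,(1-Y_{22})^{-1}Y_{21}a)$. This is the unique vector $\psi=(a,\psi_2)$ with $(Y\psi)_2=\psi_2$, and $(Y\psi)_1=Y^{[n]}a$. Therefore $|a|^2-|Y^{[n]}a|^2=|\psi|^2-|Y\psi|^2$, that is,
\begin{equation}\label{eq:flux}
1-(Y^{[n]})^*Y^{[n]}=E^*DE .
\end{equation}
Since $E^*E\ge1$, it follows that $\|Y^{[n]}\|\le\|Y\|$. The description of $Ea$ also shows that $(Y^{[l]})^{[n]}=Y^{[n]}$ for $n\le l\le N$.

Now let $Y$ be isotropic. Let $\mathcal F_l$ be generated by the singular values of $Y^{[m]}$ for $m\ge l$ and the corner entries $(Y^{[m]})_{mm}$ for $m>l$. For $u,v\in U(l)$, the substitution $Y\mapsto(u\oplus1)Y(v\oplus1)$ preserves these data and sends $Y^{[l]}$ to $uY^{[l]}v$. Hence
\begin{equation}\label{eq:markov}
Y^{[l]}\text{ is isotropic conditionally on }\mathcal F_l .
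\end{equation}
We call $Y^{[N]},Y^{[N-1]},\dots$ the \emph{closing chain}, and write $g_l$ and $\rho_l$ for the conductance and the resistance of $Y^{[l]}$.

\begin{prop}\label{prop:commute}
Let $Y$ be the reflection matrix of the wire \eqref{eq:wire}. The transmission eigenvalues of $Y^{[n]}$ have the same law as those of a wire with $n$ channels whose scatterers have the reflection matrices $Y_1^{[n]},\dots,Y_M^{[n]}$.
\end{prop}

\begin{proof}
Suppose that $T=T'\oplus0$ with $T'$ of size $n$, so that $\Gamma=\Gamma'\oplus1$. For $a\in\mathbb C^n$, the vector $\psi=Q(a,0)$ solves $\psi=(a,0)+\Gamma Y\psi$. The second block of this equation says that $\psi=E\psi_1$, and the first then gives $\psi_1=(1-\Gamma'Y^{[n]})^{-1}a$. By \eqref{eq:flux},
\begin{equation}\label{eq:reduce}
(T'\oplus0)\circ Y=(T'\circ Y^{[n]})\oplus0 .
\end{equation}
Let $S_0$ be the scatterer \eqref{eq:polar} with $T=1_n\oplus0$ and all unitary factors equal to $1$. By \eqref{eq:reduce}, the transmission eigenvalues of $S_0\star W$ are those of $Y^{[n]}$, padded with zeros. By associativity, they also have the law of the final state of \eqref{eq:chain} started from $1_n\oplus0$. Applying \eqref{eq:reduce} at every step gives the claim.
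\end{proof}

\subsection{The DMPK process}

The next lemma is the classical derivation of the DMPK equation \cite{MPK,MSh}.

\begin{lemma}\label{lem:fixedn}
Fix $n$ and $s>0$. Consider a sequence of wires with $n$ channels whose scatterers have deterministic transmission eigenvalues, with $\max_j\|Y_j\|\to0$ and $\sum_j\rho(Y_j)\to s$. Then the transmission eigenvalues of the wire converge in distribution to $\bT^{(n)}(s)$.
\end{lemma}

\begin{proof}
We use transfer matrices, which multiply under $\star$. The transfer matrix of a scatterer with $T=\cosh^{-2}x$ is $k\exp\big(\begin{smallmatrix}0&x\\x&0\end{smallmatrix}\big)k'$, where $k,k'$ are block diagonal unitary matrices; see \cite{Bee}. Its singular values are $e^{\pm x_i}$. By isotropy, the unitary factors can be moved to one end of the product. We are left with a product of independent matrices $\exp\big(\begin{smallmatrix}0&Z_j\\Z_j^*&0\end{smallmatrix}\big)$, where $Z_j$ is isotropic and its singular values are the inverse hyperbolic tangents of those of $Y_j$. The $Z_j$ are uniformly small, they have mean zero, and $\E Z_j\otimes Z_j=0$. By \eqref{eq:second},
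\[
\E (Z_j)_{ab}\overline{(Z_j)_{cd}}=(1+o(1))\,\rho(Y_j)\,(\delta_{ac}\delta_{bd}+\kappa\delta_{ad}\delta_{bc}).
\]
By the central limit theorem on Lie groups \cite{SV}, the product converges to the Brownian motion with this covariance, evaluated at time $s$. The radial part of this Brownian motion is \eqref{eq:DMPK}; see \cite{Cas,BD}.
\end{proof}

\begin{lemma}\label{lem:sqrt}
For all $n$ and $s>0$ we have $\E\sum_i\bT^{(n)}_i(s)^{1/2}\le4/s$. In particular, the laws of $\bT^{(n)}(s)$, $n\ge1$, are tight in $\X$.
\end{lemma}

\begin{proof}
In the variables $T_i$, the generator of \eqref{eq:DMPK} is
\[
\mathcal L=\frac2\beta\sum_iT_i^2\big((1-T_i)\partial_i^2-\partial_i\big)+2\sum_{i\ne l}\frac{T_iT_l(1-T_i)}{T_i-T_l}\,\partial_i .
\]
The function $f=\sum_iT_i^{1/2}=\sum_i1/\cosh x_i$ is smooth and bounded, and
\[
\mathcal Lf\le-\frac f{2\beta}-\sum_{i<l}\frac{\sqrt{T_iT_l}}{\sqrt{T_i}+\sqrt{T_l}}\le-\frac f4-\frac{f^2-p_1}4\le-\frac{f^2}4 .
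\]
Hence $\frac{d}{ds}\E f\le-(\E f)^2/4$, which gives the bound. The set $\{f\le L\}$ is compact in $\X$, because $T_i\le L^2/i^2$ on it.
\end{proof}

\section{Analysis of the closing chain}\label{sec:closing}

\subsection{Closing one channel}

Let $n\ge2$, and let $Y$ be an isotropic $n\times n$ contraction with deterministic singular values. Primes denote the quantities attached to $Y^{[n-1]}$. Let $e$ be the last basis vector, and put
\[
z=e^*Ye,\qquad \chi=\mathbf 1_{\{|z|\le1/2\}} .
\]
By \eqref{eq:conc} we have $\Prob(\chi=0)\le Ce^{-cn}$. If $\|Y\|\le1/2$, then $\chi=1$.

\begin{lemma}\label{lem:one}
The following estimates hold.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\E g'\le g$.
\item For every $k\ge1$, $\ |\E\chi(p_k'-p_k)|+\E\chi(p_k'-p_k)^2\le C_kg^2/n^2$.
\item If $g\ge16$ or $\|Y\|\le1/2$, then
\begin{equation}\label{eq:onestep}
|\E\chi(\rho'-\rho)|\lesssim\frac{\|Y\|^2\rho}{n^2},\qquad \E\chi(\rho'-\rho)^2\lesssim\frac{\|Y\|^2\rho}{n^2g^2}.
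\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varphi=(1-z)^{-1}$, $\alpha=e^*(1-Y^*Y)e$ and $\widetilde\alpha=e^*(1-YY^*)e$. The matrix $E$ in \eqref{eq:flux} consists of the first $n-1$ columns of $F=1+\varphi ee^*Y$, and $Fe=\varphi e$. Thus
\[
EE^*=FF^*-|\varphi|^2ee^*=1+\varphi ee^*Y+\overline\varphi Y^*ee^*-|\varphi|^2\widetilde\alpha\,ee^* .
\]
The nonzero eigenvalues of $D'=E^*DE$ are those of $D+H$, where $H=D^{1/2}(EE^*-1)D^{1/2}$. We have
\begin{equation}\label{eq:trH}
\tr(D^{k-1}H)=2\Re(\varphi\,e^*YD^ke)-|\varphi|^2\widetilde\alpha\,e^*D^ke ,
\end{equation}
and for $k=1$ this is the exact formula
\begin{equation}\label{eq:exact}
\Delta:=g'-g=2\Re(\varphi\,e^*YDe)-|\varphi|^2\alpha\widetilde\alpha .
\end{equation}
Replace $Y$ by $e^{i\vartheta}Y$ and average over $\vartheta$. This does not change $\chi$, $\alpha$ or $\widetilde\alpha$. The first term of \eqref{eq:trH} averages to zero, and $|\varphi|^2$ averages to $(1-|z|^2)^{-1}$.

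\paragraph{Items (a) and (b)}
Item (a) follows from \eqref{eq:exact} and the averaging. Since $YDY^*\le1-YY^*$, we have $\chi\|H\|_1\lesssim\alpha+\widetilde\alpha$. Both $D$ and $D+H$ have spectrum in $[0,1]$, so
\[
p_k'-p_k=k\tr(D^{k-1}H)+\bigO(k^2\|H\|_1^2).
\]
After averaging, $\chi\tr(D^{k-1}H)$ is $\bigO(\alpha\widetilde\alpha)$. The $L^4$ norms of $\alpha$ and $\widetilde\alpha$ are $\bigO(g/n)$ by \eqref{eq:sphere1}, and (b) follows.

\paragraph{Item (c)}
Set $\Delta_0=g(g+\kappa)/(n\nh-h)$, so that $0\le\Delta_0\le g/n$. From $g'=g+\Delta$ and $h'=h-1-\Delta$ we obtain
\begin{equation}\label{eq:rhodiff}
\rho'-\rho=-\frac{n\nh-h}{\nh(\nh-1)}\cdot\frac{\Delta+\Delta_0}{gg'},\qquad
\frac1{g'}=\frac1{g-\Delta_0}-\frac{\Delta+\Delta_0}{g'(g-\Delta_0)} .
\end{equation}
When $\chi=1$ we have $g'\ge3g/8$ and $g\ge1$. Indeed, either $g\ge16$ and $|\Delta|\le8$, or $\|Y\|\le1/2$ and $g'\ge3(n-1)/4$. By \eqref{eq:rhodiff}, it is therefore enough to prove
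\begin{equation}\label{eq:claim}
|\E\chi(\Delta+\Delta_0)|+\E\chi(\Delta+\Delta_0)^2\lesssim\|Y\|^2\,\frac{gh}{n^3}.
\end{equation}
Let $q=g-p_2=\sum_iT_i(1-T_i)$. The averaging and \eqref{eq:sphere2} give
\begin{equation}\label{eq:mean}
\E\chi(\Delta+\Delta_0)=\E\chi\Big(\Delta_0-\frac{\alpha\widetilde\alpha}{1-|z|^2}\Big),\qquad
\Delta_0-\E\alpha\widetilde\alpha=\frac{\kappa q+\Delta_0h}{n\nh}.
\end{equation}

Suppose first that $\|Y\|>1/2$. We have $q\le\min(g,h)\le2gh/n$. By \eqref{eq:sphere1}, each of the quantities
\[
\Delta_0-\E\alpha\widetilde\alpha,\qquad \Delta_0\,\Prob(\chi=0),\qquad \E|z|^2\alpha\widetilde\alpha,\qquad \E|e^*YDe|^2,\qquad \Var(\alpha\widetilde\alpha)
\]
is $\bigO(gh/n^3)$. For the second one we used $\Prob(\chi=0)\le4\E|z|^2\lesssim h/n^2$. For the last one we used $\alpha,\widetilde\alpha\in[0,1]$ and $\Var\alpha=\Var\widetilde\alpha\le\min(g,h)/n^2$. The first three bounds and \eqref{eq:mean} control the mean in \eqref{eq:claim}. The second moment is controlled because $\Delta+\alpha\widetilde\alpha=\bigO(|e^*YDe|+|z|\alpha\widetilde\alpha)$ when $\chi=1$.

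Now suppose that $\sigma:=\|Y\|^2\le1/4$. Then $\chi=1$ and $g\asymp n$, so the bound to be proved is $\bigO(\sigma h/n^2)$. The numbers $q/h$, $\Delta_0$ and $\alpha\widetilde\alpha/(1-|z|^2)$ are all $1+\bigO(\sigma)$, and $\E|z|^2=(1+\kappa)h/(n\nh)$. Thus the leading terms cancel in
\[
\E(\Delta+\Delta_0)=\frac{\kappa q+\Delta_0h}{n\nh}-\E\frac{\alpha\widetilde\alpha|z|^2}{1-|z|^2}=\bigO\Big(\frac{\sigma h}{n^2}\Big).
\]
Let $w=e^*YY^*Ye$. Using $2\Re(\varphi z)=|\varphi|^2(1-|z|^2)-1$, we rewrite \eqref{eq:exact} as
\[
\Delta=-\alpha\widetilde\alpha+(|\varphi|^2-1)(1-\alpha\widetilde\alpha)-|\varphi z|^2-2\Re(\varphi w)
=-\alpha\widetilde\alpha+\bigO(\sqrt\sigma|z|+|w|).
\]
By \eqref{eq:sphere1}, $\Var(\alpha\widetilde\alpha)$, $\sigma\E|z|^2$ and $\E|w|^2$ are $\bigO(\sigma h/n^2)$. The same then holds for $\Var\Delta$, and \eqref{eq:claim} is proved.
\end{proof}

\subsection{Closing many channels}

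The errors in \eqref{eq:onestep} are summable in $n$, so resistance is nearly conserved along the closing chain.

\begin{lemma}\label{lem:many}
Let $Y$ be an isotropic $N\times N$ contraction with deterministic singular values and resistance $\rho$, and let $1\le n\le N$. There is an absolute constant $c_0>0$ such that, in each of the following cases, one can find random variables $A$ and $B$ with $\E B=0$, $\rho+A+B\ge0$, and the stated properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item If $\|Y\|\le\varepsilon\le1/2$, then $\rho_n=\rho+A+B$, where
\[
\E|A|\lesssim\varepsilon^2\rho/n,\qquad \E B^2\lesssim\varepsilon^2\rho/n^3 .
\]
\item Suppose that $\rho\le a\le c_0$ and $n\ge1/c_0$, and put $b=a+1/n$. Then
\[
\E|A|\lesssim\rho/n,\qquad \E B^2\lesssim\rho b^2/n .
\]
Outside an $\mathcal F_n$-measurable event of probability at most $C\rho b^2/(a^2n)+Ce^{-cn}$, we have $\rho_n=\rho+A+B$ and $\max_{n\le l\le N}\rho_l\le2a$.
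\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:markov}, Lemma \ref{lem:one} applies conditionally at each step. In case (a), every step has $\chi=1$, $\|Y^{[l]}\|\le\varepsilon$ and $g_l\ge3l/4$, and we set $\widetilde\rho_l=\rho_l$. In case (b), let $\widetilde\rho_l$ be the process $\rho_l$, frozen as soon as it exceeds $2a$, and frozen at its previous value as soon as a step has $\chi=0$. Before it is frozen, \eqref{eq:ohm} gives $1/g_l\le4b\le1/16$.

In both cases \eqref{eq:onestep} yields $\E\widetilde\rho_{l-1}\le(1+C/l^2)\E\widetilde\rho_l$, and hence $\E\widetilde\rho_l\lesssim\rho$. Let $A$ and $B$ be the predictable part and the martingale part of $\widetilde\rho_n-\rho$. Summing \eqref{eq:onestep} over $l>n$ gives the moment bounds. In case (b), the total variation of the predictable part is at most $Ca/n\le a/2$. So $\widetilde\rho_l$ can exceed $2a$ only if the martingale exceeds $a/2$, which has probability at most $4\E B^2/a^2$ by Doob's inequality. The probability that some step has $\chi=0$ is at most $Ce^{-cn}$.
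\end{proof}

Next, closing turns a small Hilbert-Schmidt norm into a small operator norm.

\begin{lemma}\label{lem:norm}
Let $\eta>0$ be smaller than a suitable absolute constant. Let $Y$ be an isotropic $m\times m$ contraction with deterministic singular values, $h\le\eta^4m$ and $\eta^2m\ge1$. For $n=\lceil\eta^2m\rceil$ we have
\[
\Prob(\|Y^{[n]}\|>C\eta)\le Ce^{-\eta^2m}.
\]
\end{lemma}

\begin{proof}
Write $Y=U\Sigma V$ with the singular values in decreasing order, and let $P$ be the projection on the first $n$ coordinates. At most $n$ singular values exceed $\eta$, so $\|Y-UP\Sigma PV\|\le\eta$. For unit vectors $a,b$ in the range of $P$, the variables $a^*Ub$, $a^*Vb$ and $a^*VUb$ have mean zero and are Lipschitz functions of the Haar matrices, with bounded constants. By \eqref{eq:conc} and a union bound over a $1/4$-net of such pairs, of size at most $9^{4n}$, the norms of $PUP$, $PVP$ and $PVUP$ are $\bigO(\eta)$ with probability at least $1-Ce^{-\eta^2m}$.

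On this event $\|PY\|$, $\|YP\|$ and $\|Y^2\|$ are $\bigO(\eta)$. Thus $Y_{11}$, $Y_{12}$, $Y_{21}$ and $Y_{22}^2=(Y^2)_{22}-Y_{21}Y_{12}$ all have norm $\bigO(\eta)$. It follows that $(1-Y_{22})^{-1}=(1+Y_{22})(1-Y_{22}^2)^{-1}$ has norm at most $4$, and we conclude by \eqref{eq:closing}.
\end{proof}

\subsection{Closing the scatterers of a wire}

\begin{prop}\label{prop:slices}
Consider a sequence of wires with $R$ bounded. Let $n=n(N)\ge1$ satisfy $n/G_*\to0$ and $\liminf nR>0$. Then, in probability,
\begin{equation}\label{eq:slices}
\max_j\|Y_j^{[n]}\|\to0,\qquad \frac1{R^2}\Big(\sum_j\rho(Y_j^{[n]})-R\Big)\to0 .
\end{equation}
\end{prop}

\begin{proof}
Fix $\varepsilon\in(0,1/2)$. Consider one scatterer, with reflection matrix $Y$, conductance $G$ and resistance $\rho\le1/G$. We claim that, for $N$ large and outside an event of probability at most $C_\varepsilon\rho/G$, we have $\|Y^{[n]}\|\le\varepsilon$ and $\rho_n=\rho+A+B$, where $\E B=0$ and
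\begin{equation}\label{eq:AB}
\E|A|\le\rho\Big(\frac{C\varepsilon^2}n+\frac{C_\varepsilon}G\Big),\qquad
\E B^2\le\rho\Big(\frac{C\varepsilon^2}{n^3}+\frac{C_\varepsilon}{G^3}\Big).
\end{equation}
All these bounds are proportional to $\rho$. This is what allows us to sum them without any restriction on $M$.

If $\|Y\|\le\varepsilon$, the claim is Lemma \ref{lem:many}(a). Otherwise $h\ge\varepsilon^2$. Considering the cases $N\le2G$ and $N>2G$ separately, we find $\rho\ge\varepsilon^2/(4G^2)$. Any probability that is exponentially small in $G$ is then at most $C_\varepsilon\rho/G$.

Choose $\eta$ so that $C\eta\le\varepsilon$ in Lemma \ref{lem:norm}, and put $m=\lfloor\eta^4G/4\rfloor$ and $n_1=\lceil\eta^2m\rceil$. For $N$ large we have $n\le n_1\le m\le N$. Apply Lemma \ref{lem:many}(b) from $N$ down to $n_1$, with $a=1/G$. This produces the terms with $C_\varepsilon$ in \eqref{eq:AB} and an exceptional event of probability at most $C_\varepsilon\rho/G$. Outside this event $\rho_m\le2/G$. The latter inequality implies
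\[
h(Y^{[m]})\le\rho_m\,m(m+1)\le\eta^4m .
\]
By Lemma \ref{lem:norm}, applied conditionally on $\mathcal F_m$, we get $\|Y^{[n_1]}\|\le\varepsilon$ outside a further event of exponentially small probability. If neither exceptional event occurs, we apply Lemma \ref{lem:many}(a) conditionally on $\mathcal F_{n_1}$, from $n_1$ down to $n$. The expectation of $\rho_{n_1}$ on this good event is $\bigO(\rho)$, so we obtain the terms with $C\varepsilon^2$. This proves the claim.

We now sum over the independent scatterers. The exceptional events have total probability at most $C_\varepsilon R/G_*\to0$. Since $1/n=\bigO(R)$ and $1/G_*=o(R)$, \eqref{eq:AB} gives
\[
\E\Big|\sum_j(A_j+B_j)\Big|\le\big(\bigO(\varepsilon)+o(1)\big)R^2 .
\]
Finally, $\sum_j\rho(Y_j)=R+\bigO(R/N)=R+o(R^2)$, because $N\ge G_*$. As $\varepsilon$ is arbitrary, \eqref{eq:slices} follows.
\end{proof}

\section{Analysis of wires of weak scatterers}\label{sec:weak}

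In the first two subsections, $0\le T\le1$ is a deterministic diagonal matrix of size $n$, with power sums $p_k$ and $g=p_1$. The matrix $Y$ is an isotropic $n\times n$ contraction with deterministic singular values and $\|Y\|\le\varepsilon\le1/4$. We write $\rho$ for the resistance of $Y$, and
\begin{equation}\label{eq:omega}
\omega=\frac{\tr Y^*Y}n\le\varepsilon^2,\qquad\text{so that}\qquad \frac\omega{\nh}=(1-\omega)\rho .
\end{equation}
With $Q$ and $\Gamma$ as in \eqref{eq:circ} and $X=YQ$, the relation $\Gamma^2+T=1$ gives
\begin{equation}\label{eq:poisson}
Q^*(1-Y^*Y)Q=Q+Q^*-1-X^*TX .
\end{equation}

\subsection{Loop equations}

\begin{lemma}\label{lem:loop}
We have
\begin{equation}\label{eq:loop}
\E\tr(XTX^*T)=\frac{\rho g^2}{1+\rho g}+\kappa\rho p_2+\bigO(\varepsilon^2\omega).
\end{equation}
\end{lemma}

\begin{proof}
We first prove a cruder estimate that depends on a complex parameter, assuming only $\|Y\|\le1/2$. For $|w|\le1$, put
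\[
Z=wY^*,\qquad \widetilde Q=(1-Z\Gamma)^{-1},\qquad \widetilde X=\widetilde QZ,\qquad \Phi(A,B)=\E\tr(XA\widetilde XB),
\]
where $A,B$ are diagonal contractions. We claim that
\begin{equation}\label{eq:planar}
\Phi(T,T)=\frac{g^2}n\cdot\frac{w\omega}{1-w\omega(1-g/n)}+\bigO(\omega).
\end{equation}

For a complex matrix $H$, consider the two derivations given by
\begin{align*}
\partial Y&=HY+\kappa YH^\tp, & \partial Z&=-ZH-\kappa H^\tp Z,\\
\partial'Y&=YH+\kappa H^\tp Y, & \partial'Z&=-HZ-\kappa ZH^\tp .
\end{align*}
For anti-Hermitian $H$ they generate symmetries of the law of $Y$. By linearity, $\E\partial F=\E\partial'F=0$ for all $H$ and every analytic function $F$ of $(Y,Z)$. For a matrix-valued $F$, we take $H$ to be the matrix unit $E_{ab}$, select the $(a,b)$ entry, and sum over $a$ and $b$. A term $M_1HM_2$ then becomes $\tr M_1\tr M_2$, and a term $M_1H^\tp M_2$ becomes $\tr(M_1M_2^\tp)$. In the two cases below, each term of the second kind contains a factor $Y$ and a factor $Z$, so it is $\bigO(\|Y\|_{\HS}^2)=\bigO(n\omega)$.

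Up to terms with $H^\tp$, we have $\partial X=(1+X\Gamma)HX$ and $\partial\widetilde X=-\widetilde XH(1+\Gamma\widetilde X)$. The choice $F=XA\widetilde XB$ gives
\begin{equation}\label{eq:SD1}
\E\big[\tr(1+X\Gamma)\tr(XA\widetilde XB)-\tr(XA\widetilde X)\tr\big((1+\Gamma\widetilde X)B\big)\big]=\bigO(n\omega).
\end{equation}
In the same sense, $\partial'Q=(Q-1)HQ$ and $\partial'\widetilde Q=-\widetilde QH(\widetilde Q-1)$. The choice $F=ZYQ\widetilde Q$, whose trace is $\tr(X\widetilde X)$, gives
\begin{equation}\label{eq:SD2}
\E\big[\tr(ZYQ)\tr(Q\widetilde Q)-\tr(X\widetilde X)\tr\widetilde Q\big]=\bigO(n\omega).
\end{equation}
Every trace here is a Lipschitz function of the Haar matrices with constant $\bigO(\|Y\|_{\HS})$. By \eqref{eq:conc} it has variance $\bigO(\omega)$, so the expectations factorize up to $\bigO(\omega)$. By phase invariance, $\E X=\E\widetilde X=0$ and $\E\tr(ZYQ)=wn\omega$. Since $Q=1+\Gamma X$ and $\widetilde Q=1+\widetilde X\Gamma$, equations \eqref{eq:SD1} and \eqref{eq:SD2} become
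\[
\Phi(A,B)=\frac{\tr B}n\,\Phi(A,1)+\bigO(\omega),\qquad
\Phi(1,1)=w\omega\big(n+\Phi(1,\Gamma^2)\big)+\bigO(\omega).
\]
Moreover $\Phi(A,B)=\Phi(B,A)$, because $Y^\tp$ has the same law as $Y$. As $\tr\Gamma^2=n-g$ and $|w\omega|\le1/4$, these relations imply \eqref{eq:planar}.

We return to $\|Y\|\le\varepsilon\le1/4$. Let $f(w)$ be $\Phi(T,T)$ minus the main term in \eqref{eq:planar}. By phase invariance, multiplying $Y$ by $\lambda>0$ has the same effect on $f$ as multiplying $w$ by $\lambda^2$. Applying \eqref{eq:planar} to $Y/(2\varepsilon)$, we see that $f$ is analytic and $\bigO(\omega/\varepsilon^2)$ on the disc $|w|\le1/(4\varepsilon^2)$. Since $f(0)=0$, Cauchy's estimates give $f(1)=f'(0)+\bigO(\varepsilon^2\omega)$. By \eqref{eq:second} and \eqref{eq:omega},
\[
f'(0)=\frac\omega{\nh}(g^2+\kappa p_2)-\frac{\omega g^2}n=\kappa\rho\Big(p_2-\frac{g^2}n\Big)+\bigO(\varepsilon^2\omega).
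\]
With $\rho_+=\rho\nh/n$, the main term of \eqref{eq:planar} at $w=1$ equals
\[
\frac{\rho_+g^2}{1+\rho_+g}=\frac{\rho g^2}{1+\rho g}+\frac{\kappa\rho g^2}n+\bigO(\varepsilon^2\omega).
\]
Adding the last two formulas gives \eqref{eq:loop}.
\end{proof}

\subsection{Adding one scatterer}

Let $p_k'$ be the power sums of $T\circ Y$, and define the polynomials
\[
F_k(m_1,\dots,m_k)=k\Big(\sum_{a=1}^{k-1}m_am_{k-a}-\sum_{a=1}^km_am_{k+1-a}\Big).
\]

\begin{lemma}\label{lem:add}
For $k=1,2,3$ we have $\E(p_k'-\E p_k')^4\lesssim\omega^2$, and
\begin{align}
\E p_1'&=\frac g{1+\rho g}-\kappa\rho p_2+\bigO(\varepsilon^2\omega),\label{eq:add1}\\
\Var p_1'&=\frac4\beta\,\rho\,(p_2-p_3)+\bigO(\varepsilon\omega),\label{eq:add2}\\
\frac{\E p_k'-p_k}n&=n\rho\,F_k\Big(\frac{p_1}n,\dots,\frac{p_k}n\Big)+\bigO\big((\varepsilon+1/n)\,\omega\big).\label{eq:add3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:poisson},
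\begin{equation}\label{eq:pk}
p_k'=\tr\big(T(Q+Q^*-1-X^*TX)\big)^k .
\end{equation}
Since $\E Q=1$, formula \eqref{eq:add1} follows from Lemma \ref{lem:loop}. As a function of the Haar matrices, $p_k'$ has Lipschitz constant $\bigO(\|Y\|_{\HS})$, so \eqref{eq:conc} gives the bound on the fourth moment.

The difference $p_1'-p_1-2\Re\tr(T\Gamma Y)$ contains only terms of degree at least two in $Y$ and $Y^*$. Its Lipschitz constant is $\bigO(\varepsilon\|Y\|_{\HS})$, and its variance is $\bigO(\varepsilon^2\omega)$. By \eqref{eq:second}, the variance of $2\Re\tr(T\Gamma Y)$ is $2(1+\kappa)(p_2-p_3)\omega/\nh$. This proves \eqref{eq:add2}.

Finally, expand \eqref{eq:pk} in powers of $Y$ and $Y^*$. The terms of degree at least three sum to $\bigO(\varepsilon\|Y\|_{\HS}^2)$. Among the terms of degree one and two, phase invariance leaves only
\[
k\sum_{a=1}^{k-1}\tr(T^a\Gamma YT^{k-a}Y^*\Gamma)-k\tr(T^kY^*TY).
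\]
By \eqref{eq:second}, the expectation of this expression is
\[
\frac{k\omega}{\nh}\Big(\sum_{a=1}^{k-1}(p_a-p_{a+1})p_{k-a}-p_1p_k\Big)+\bigO(\omega).
\]
Together with \eqref{eq:omega}, this gives \eqref{eq:add3}.
\end{proof}

\subsection{A central limit theorem}

\begin{prop}\label{prop:weakCLT}
Consider a sequence of wires with $n\to\infty$ channels whose scatterers have deterministic transmission eigenvalues. Let $r_j=\rho(Y_j)$. Suppose that $\varepsilon=\max_j\|Y_j\|\to0$ and $n\sum_jr_j\to\Lambda\in(0,\infty)$, and put $u=1+\Lambda$. Then the conductance $g$ of the wire satisfies
\begin{equation}\label{eq:ZLambda}
g-\Big(\frac1n+\sum_jr_j\Big)^{-1}\ \Rightarrow\ Z_\Lambda\sim\Normal\Big(-\frac\kappa3\Big(1-\frac1{u^3}\Big),\ \frac2{15\beta}\Big(1-\frac6{u^5}+\frac5{u^6}\Big)\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $p_k(j)$ be the power sums along the chain \eqref{eq:chain}, and put $u_j=1+n(r_1+\dots+r_j)$. The numbers $\omega_j$ defined by \eqref{eq:omega} satisfy $\omega_j=(1+o(1))(u_j-u_{j-1})$. Hence $\max_j\omega_j\to0$ and $\sum_j\omega_j\to\Lambda$. Constants in this proof may depend on $\Lambda$.

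By Lemma \ref{lem:add}, the vector $(p_1(j),p_2(j),p_3(j))/n\in[0,1]^3$ follows the Euler scheme for the closed system $m_k'=F_k(m)$, $m_k(1)=1$, $k\le3$, on the grid $(u_j)$. The total drift error is $o(1)$, and the martingale error has variance $\bigO(n^{-2})$. Doob's and Gronwall's inequalities give
\begin{equation}\label{eq:LLN}
\max_j\big|p_k(j)/n-m_k(u_j)\big|\to0\quad\text{in probability},\qquad k\le3 .
\end{equation}
The system is triangular, and its solution is
\begin{equation}\label{eq:mk}
m_1(v)=\frac1v,\qquad m_2(v)=\frac2{3v}+\frac1{3v^4},\qquad m_3(v)=\frac8{15v}+\frac1{3v^4}-\frac1{5v^6}+\frac1{3v^7}.
\end{equation}

Let $\bar g_j=n/u_j$, so that $\bar g_j=\bar g_{j-1}/(1+r_j\bar g_{j-1})$. Put $\delta_j=p_1(j)-\bar g_j$. The left side of \eqref{eq:ZLambda} is $\delta_M$. By \eqref{eq:add1},
\begin{equation}\label{eq:delta}
\delta_j=\frac{\delta_{j-1}}{(1+r_j\bar g_{j-1})(1+r_jp_1(j-1))}-\kappa r_jp_2(j-1)+\xi_j+\bigO(\varepsilon^2\omega_j),
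\end{equation}
where the $\xi_j$ are martingale differences. The coefficient of $\delta_{j-1}$ lies in $(0,1]$, so $\E\delta_j^2\le(1+C\omega_j)\E\delta_{j-1}^2+C\omega_j$. Since $\delta_0=0$, we get $\max_j\E\delta_j^2=\bigO(1)$.

The same coefficient equals $(u_{j-1}/u_j)^2+\bigO(r_j|\delta_{j-1}|)$, and $\sum_jr_j\E\delta_{j-1}^2=\bigO(1/n)$. Solving \eqref{eq:delta}, we obtain
\[
\delta_M=\sum_{j=1}^M\frac{u_j^2}{u_M^2}\big(\xi_j-\kappa r_jp_2(j-1)\big)+o(1)
\]
in probability. We have $\sum_j\E\xi_j^4\lesssim\sum_j\omega_j^2\to0$, and the conditional variances of the $\xi_j$ are given by \eqref{eq:add2}. By \eqref{eq:LLN} and the martingale central limit theorem, $\delta_M$ converges to a Gaussian variable with mean and variance
\[
-\frac\kappa{u^2}\int_1^uv^2m_2(v)\,dv\qquad\text{and}\qquad\frac4{\beta u^4}\int_1^uv^4\big(m_2(v)-m_3(v)\big)\,dv .
\]
Inserting \eqref{eq:mk} gives \eqref{eq:ZLambda}.
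\end{proof}

\section{Proofs of main results}\label{sec:proofs}

In this section $Y$ is the reflection matrix of the whole wire, $T$ is its sequence of transmission eigenvalues, and $g$ and $\rho$ are its conductance and resistance. The corresponding objects for $Y^{[l]}$ are $T^{[l]}$, $g_l$ and $\rho_l$. Conditionally on $T$, the matrix $Y$ is isotropic, so Section \ref{sec:closing} applies to it. By Lemma \ref{lem:one}(a), the sequence $g_N,g_{N-1},\dots$ is a nonnegative supermartingale.

\subsection{Proof of Theorem \ref{thm:UCF}}

Fix $\Lambda\ge1$ and let $n=\lceil\Lambda/R\rceil$. Then $n\to\infty$, and $n/G_*\to0$ by \eqref{eq:H}. By Proposition \ref{prop:commute}, $g_n$ is distributed as the conductance of a wire made of the closed scatterers. We condition on the singular values of these scatterers. Proposition \ref{prop:slices} shows that the hypotheses of Proposition \ref{prop:weakCLT} hold in probability, and that the centering in \eqref{eq:ZLambda} equals $(R+1/n)^{-1}+o(1)$ in probability. Hence $g_n-(R+1/n)^{-1}\Rightarrow Z_\Lambda$. By \eqref{eq:ohm}, this means that
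\begin{equation}\label{eq:closedwire}
\frac{\rho_n-R}{R^2}\ \Rightarrow\ -\Big(1+\frac1\Lambda\Big)^2Z_\Lambda-\frac\kappa\Lambda .
\end{equation}

It remains to reopen the channels. By the supermartingale property and Markov's inequality,
\[
\Prob\big(g\le1/(8R)\big)\le2\,\Prob\big(g_n\le1/(4R)\big).
\]
The right side tends to zero, since $Rg_n\to\Lambda/(1+\Lambda)\ge1/2$ in probability. Thus $\rho\le8R$ with probability tending to one. On this event we apply Lemma \ref{lem:many}(b) conditionally on $T$, with $a=8R$ and $b\le9R$. The exceptional probability tends to zero, $\E|A|\lesssim R^2/\Lambda$, and $\E B^2\lesssim R^4/\Lambda$. Therefore, for every $\delta\in(0,1)$,
\begin{equation}\label{eq:reopen}
\limsup_{N\to\infty}\Prob\big(|\rho_n-\rho|>\delta R^2\big)\lesssim\frac1{\delta^2\Lambda}.
\end{equation}
Letting $\Lambda\to\infty$ in \eqref{eq:closedwire} and \eqref{eq:reopen}, we obtain
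\[
\frac{\rho-R}{R^2}\ \Rightarrow\ \Normal\Big(\frac\kappa3,\ \frac2{15\beta}\Big).
\]
By \eqref{eq:H} we have $1/N=o(R)$. So \eqref{eq:ohm} gives $1/g-(R+1/N)=\rho-R+o(R^2)$ in probability, and \eqref{eq:UCF} follows.

For the DMPK process, fix $N$ and take $M$ identical barriers, each with $\rho(Y_j)=R/M$. As $M\to\infty$, this wire converges to $\bT^{(N)}(R)$ by Lemma \ref{lem:fixedn}, and $G_*\to N$. Choose $M=M(N)$ so that $G_*\ge N/2$ and the laws of the two conductances are within $1/N$ in the L\'evy metric. These wires satisfy \eqref{eq:H}. Their Ohmic resistance is $R\Nh/N$, which changes the centering in \eqref{eq:UCF} by $\bigO(1/(NR))=o(1)$. The first part of the theorem therefore implies the second. \qed

\subsection{Proof of Theorem \ref{thm:scaling}}

Take any sequence of wires with $R\to s$ and $G_*\to\infty$. Such sequences exist; identical barriers give an example. For fixed $n$, Propositions \ref{prop:commute} and \ref{prop:slices} and Lemma \ref{lem:fixedn} give
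\begin{equation}\label{eq:fixedn}
T^{[n]}\ \Rightarrow\ \bT^{(n)}(s),\qquad N\to\infty .
\end{equation}

\paragraph{Tightness of the conductance}
Let $L$ be a large integer, and apply Lemma \ref{lem:many}(b) with $a=1/(8L)$ and $n=8L$. If $g\ge8L$, then $\rho\le a$. With conditional probability at least $1/2$ we then have $\rho_n\le2a$, which implies $g_n\ge L$ by \eqref{eq:ohm}. Hence \eqref{eq:fixedn} and Lemma \ref{lem:sqrt} show that $\limsup_N\Prob(g\ge8L)\le8/(sL)$. The maximal inequality for nonnegative supermartingales yields
\begin{equation}\label{eq:tight}
\limsup_{N\to\infty}\Prob\Big(\max_{1\le l\le N}g_l>L^2\Big)\le\frac8{sL}+\frac8L .
\end{equation}

\paragraph{Reopening the channels}
Fix $k$. Run the closing chain from $N$ down to $n$, and freeze it when $g_l>L^2$ or when a step has $\chi=0$, as in the proof of Lemma \ref{lem:many}. By Lemma \ref{lem:one}(b), the predictable part of the change of $p_k$ and the variance of its martingale part are both at most $C_kL^4/n$. The probability that some step has $\chi=0$ is at most $Ce^{-cn}$. Combining this with \eqref{eq:tight} and letting $L\to\infty$ last, we obtain, for every $\delta>0$,
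\begin{equation}\label{eq:approx}
\lim_{n\to\infty}\limsup_{N\to\infty}\Prob\big(|p_k(T)-p_k(T^{[n]})|>\delta\big)=0 .
\end{equation}

\paragraph{Identification of the limit}
The map $p:T\mapsto(p_k(T))_{k\ge1}$ is a homeomorphism of $\X$ onto its image in $\mathbb R^{\mathbb N}$. Indeed, the $p_k$ are the moments of the finite measure $\sum_iT_i\delta_{T_i}$ on $[0,1]$. Their convergence to the power sums of an element of $\X$ thus implies convergence of every $T_i$ and of $\sum_iT_i$, and hence convergence in $\ell^1$.

By Lemma \ref{lem:sqrt}, the sequence $\bT^{(n)}(s)$ has subsequential limits in $\X$. If $\bT$ is any of them, then \eqref{eq:fixedn} and \eqref{eq:approx} give $p(T)\Rightarrow p(\bT)$, and so $T\Rightarrow\bT$ in $\X$. It follows that all subsequential limits have the same law. This law does not depend on the wires, which proves both assertions. \qed

\subsection{Proof of Theorem \ref{thm:ends}}

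\paragraph{Proof of \eqref{eq:metal}}
Let $s_i\to0$. By Theorem \ref{thm:scaling}, for each $i$ there is a wire with $R=s_i$, $RG_*\ge i$ and $NR^2\ge i$, whose conductance is within $1/i$ of $\bg(s_i)$ in the L\'evy metric. For these wires $(R+1/N)^{-1}=1/s_i+o(1)$, and Theorem \ref{thm:UCF} gives \eqref{eq:metal}.

\paragraph{Proof of \eqref{eq:insulator}}
Fix $\delta>0$. For $s\ge1$, take wires of identical barriers with $R\to s$ and $G_*\to\infty$; then all $g_l$ are positive. By \eqref{eq:tight}, there is an $L$ independent of $s\ge1$ such that $\max_lg_l\le L^2$ with probability at least $1-\delta$ for large $N$. As long as $g_l\le L^2$, Lemma \ref{lem:one}(b) shows that the relative increment $\chi(g_{l-1}/g_l-1)$ has conditional mean $\bigO(L^2/l^2)$ and conditional second moment $\bigO(1/l^2)$.

We can therefore choose $n$, independent of $s$ and $N$, so that the following holds with probability at least $1-2\delta$ for large $N$. Every step with $l>n$ has $\chi=1$, and the sum of the relative increments over $l>n$ and the sum of their squares are both at most $1/10$ in absolute value. On this event $g/2\le g_n\le2g$. Let $\bg^{(n)}(s)=\sum_i\bT_i^{(n)}(s)$. Letting $N\to\infty$ and using \eqref{eq:fixedn}, we get
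\begin{equation}\label{eq:sandwich}
\Prob\big(\bg^{(n)}(s)\le y/4\big)-2\delta\le\Prob\big(\bg(s)\le y\big)\le\Prob\big(\bg^{(n)}(s)\le4y\big)+2\delta
\end{equation}
for all $y>0$ and $s\ge1$.

For fixed $n$, the central limit theorem for the radial process \eqref{eq:DMPK} states that its smallest coordinate $x_1$ satisfies $(x_1(s)-s/\beta)/\sqrt{s/\beta}\Rightarrow\Normal(0,1)$ as $s\to\infty$; see \cite{Sch}. Since $e^{-2x_1}\le\bg^{(n)}(s)\le4ne^{-2x_1}$, statement \eqref{eq:insulator} holds with $\bg^{(n)}$ in place of $\bg$. By \eqref{eq:sandwich}, and because $\delta$ is arbitrary, it holds for $\bg$. \qed

\appendix
\section{Estimates for Haar matrices}\label{app}

Let $F$ be a complex-valued function of one or two independent Haar matrices in $U(n)$, with Lipschitz constant $L$ for the Hilbert-Schmidt norm. Then \cite{MM}
\begin{equation}\label{eq:conc}
\Prob(|F-\E F|>t)\le Ce^{-cnt^2/L^2},\qquad t>0 .
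\end{equation}

Let $Y=U\Sigma V$ be isotropic of size $n$, with $\Sigma$ deterministic and $h=\tr\Sigma^2$. By invariance, $\E Y=0$, $\E Y\otimes Y=0$, and
\begin{equation}\label{eq:second}
\E\,Y_{ab}\overline{Y_{cd}}=\frac h{n\nh}\,(\delta_{ac}\delta_{bd}+\kappa\,\delta_{ad}\delta_{bc}).
\end{equation}

For a basis vector $e$, the vectors $u=U^*e$ and $v=Ve$ are uniform on the unit sphere of $\mathbb C^n$. They are independent if $\beta=2$, and $u=\overline v$ if $\beta=1$. With $T=1-\Sigma^2$, the quantities in the proof of Lemma \ref{lem:one} are
\[
\alpha=v^*Tv,\quad \widetilde\alpha=u^*Tu,\quad z=u^*\Sigma v,\quad e^*YDe=u^*\Sigma Tv,\quad w=u^*\Sigma^3v .
\]
Represent $u$ and $v$ as normalized Gaussian vectors. For every diagonal $A\ge0$ and every $p\ge1$, one finds
\begin{gather}
\|v^*Av\|_{L^p}\le C_p\frac{\tr A}n,\qquad \|u^*Av\|_{L^p}\le C_p\frac{\|A\|_{\HS}}n,\qquad \Var(v^*Av)\le\frac{\tr A^2}{n^2},\label{eq:sphere1}\\
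\E|u^*Av|^2=\frac{(1+\kappa)\tr A^2}{n\nh},\qquad \E\,(u^*Au)(v^*Av)=\frac{(\tr A)^2+\kappa\tr A^2}{n\nh}.\label{eq:sphere2}
\end{gather}
Since $\alpha=1-v^*\Sigma^2v$, the variance bound applies to $\alpha$ with either $A=T$ or $A=\Sigma^2$.

\end{document}
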